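\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lh}{\hat\lambda}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Step}{Step}

\title{Uniform Rational Approximation\\ on Veronese and Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract:}
We consider the $N$ non-constant monomials of degree at most $d$ in real numbers $\xi_1,\ldots,\xi_m$, and approximate them by rationals with a common denominator. For every $m\geq 2$ and every $d\geq1$, we prove that the values of the uniform exponent, at points where $1$ and these monomials are linearly independent over $\Q$, form exactly the interval $[1/N,1/d]$. This solves the several-variable form of a problem of Davenport and Schmidt. As consequences, we obtain the optimal exponent of inhomogeneous polynomial approximation, and the spectrum of the uniform exponent on the flag varieties of split simple groups of rank at least $2$. The proof combines minimal points with height estimates for their apolar ideals.

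\section{Introduction} \label{sec1}

For $\theta=(\theta_1,\ldots,\theta_N)\in\R^N$ and $X\geq1$, put
$$\cL_\theta(X)=\min_{1\leq q\leq X}\ \max_{1\leq j\leq N}\ {\rm dist}(q\theta_j,\Z),$$
where $q$ is an integer. The {\em uniform exponent} $\lh(\theta)$ is the supremum of those $\lambda$ for which $\cL_\theta(X)\leq X^{-\lambda}$ for all large $X$. When $1,\theta_1,\ldots,\theta_N$ are linearly independent over $\Q$, we call the point $(1:\theta)\in\PP^N(\R)$ {\em totally irrational}; in this case $1/N\leq\lh(\theta)\leq1$. Given a variety $\cZ\subset\PP^N$ defined over $\Q$, one would like to know its {\em spectrum}, by which we mean the set of values of $\lh$ at its totally irrational real points, and above all the supremum $\lh(\cZ)$ of this set (see \cite{RoyConics}, \cite{PRquad}, \cite{Poels}).

The problem originates in the Veronese varieties. For $\xi\in\R^m$ and $d\geq1$, let $v_d(\xi)$ be the point whose coordinates are the $N=\binom{m+d}{d}-1$ non-constant monomials of degree at most $d$ in $\xi_1,\ldots,\xi_m$, and put $\lh_d(\xi)=\lh(v_d(\xi))$. The closest earlier results are these:
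\begin{itemize}
\item For $m=1$, $d\geq2$ and $\xi$ transcendental, Davenport and Schmidt \cite{DS} proved that $\lh_d(\xi)\leq1/\lfloor d/2\rfloor$. This has been refined in \cite{Laurent}, \cite{Schleischitz}, \cite{Badziahin} and \cite{PRpowers}; all these bounds are asymptotic to $2/d$.
\item For $m=1$ and $d=2$, Roy \cite{RoyPLMS} showed that the supremum is $(\sqrt5-1)/2$. He extended this to conics in \cite{RoyConics}.
\item Po\"els and Roy \cite{PRquad} computed $\lh(\cZ)$ for quadratic hypersurfaces, completing work of Kleinbock and Moshchevitin \cite{KMo}.
\item Po\"els \cite{Poels} proved that $\lh(\cZ)=1$ for a class of varieties with many rational lines, which includes Grassmannians in their Pl\"ucker embedding.
\end{itemize}

For $m\geq2$ and large $d$, the best upper bound for $\lh_d$ that we know of in the literature is obtained by discarding all variables but one, and is about $2/d$. We show that a second variable halves it.

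\begin{Th} \label{thupper}
Let $d\geq1$ and $\xi\in\R^m$. Assume that $1,\xi_1,\ldots,\xi_m$ span a $\Q$-vector space of dimension at least $3$, and that the degree $[\Q(\xi):\Q]$ is greater than $d$ (possibly infinite). Then
$$\limsup_{X\to\infty}X^{1/d}\cL_{v_d(\xi)}(X)>0 .$$
In particular $\lh_d(\xi)\leq1/d$.
\end{Th}

Neither assumption can be removed. For the first one this follows from \cite{RoyPLMS}, and for the second one from Dirichlet's theorem. At a point $(\xi_1,\xi_1^2)$, Theorem \ref{thupper} gives back the bound of Davenport and Schmidt in degree $2d$, which is known not to be optimal for transcendental $\xi_1$. By contrast, nothing can be gained in Theorem \ref{thupper}, even at points with algebraically independent coordinates.

\begin{Th} \label{thspec}
Let $m\geq2$ and $d\geq1$. The values of $\lh_d$ at the points of $\R^m$ where no non-zero rational polynomial of degree at most $d$ vanishes form the interval $[1/N,1/d]$. Each value is taken at uncountably many points with algebraically independent coordinates. Moreover, for any function $\psi$ tending to $+\infty$, uncountably many such points satisfy $\cL_{v_d(\xi)}(X)\leq\psi(X)X^{-1/d}$ for all large integers $X$.
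\end{Th}

The transference theorem of Bugeaud and Laurent \cite{BL} turns this into an optimal statement on values of polynomials.

\begin{Cor} \label{corinh}
Let $\xi$ be as in Theorem \ref{thupper}, let $\beta\in\R$ and let $w<d$. For arbitrarily large $B$ there is an integer polynomial $P$ of degree at most $d$, with coefficients at most $B$ in absolute value, such that $|P(\xi)-\beta|\leq B^{-w}$. For each $m\geq2$ there exist $\beta\in\R$, and $\xi\in\R^m$ with algebraically independent coordinates, for which this fails for every $w>d$.
\end{Cor}

Veronese varieties are flag varieties of ${\rm SL}_{m+1}$, and Theorem \ref{thupper} is also enough to deal with other split groups.

\begin{Th} \label{thflag}
Let $G$ be a split, simply connected, semisimple group over $\Q$, with fundamental weights $\omega_j$. Let $\cZ\subset\PP^N$ be the orbit of the highest weight line in the irreducible representation of highest weight $\sum d_j\omega_j\neq0$, and put $d=\max d_j$. Assume that this maximum is reached at a weight $\omega_j$ of a simple factor of rank at least $2$. Then the spectrum of $\cZ$ is $[1/N,1/d]$.
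\end{Th}

This covers Grassmannians of dimension at least $2$, embedded by any positive power of the Pl\"ucker bundle. It does not cover $\PP^1$: we do not determine $\sup\lh_d$ for $m=1$ and $d\geq3$.

\bigskip

Here are our conventions. We write $a\ll b$, or $b\gg a$, if $a\leq Cb$ with a constant $C>0$ that depends only on $\xi$ and $d$, and $a\asymp b$ if $a\ll b\ll a$. The field $\Qbar$ is viewed inside $\C$. We shall also need the following remark. If a rational linear map sends a real multiple of $(1,\theta)$ to $(1,\theta')$, then applying an integer multiple of this map to the approximants of $(1,\theta)$ gives
\begin{equation} \label{eqproj}
\cL_{\theta'}(CX)\leq C\cL_\theta(X)\quad\mbox{for some $C$ and all large $X$.}
\end{equation}
Hence $\lh(\theta')\geq\lh(\theta)$. In particular the spectrum of $\cZ$ does not depend on the choice of rational coordinates.

\bigskip

Section \ref{sec2} gathers the commutative algebra we need. In Section \ref{sec3} we attach an ideal to each approximant, estimate the heights of its graded pieces, and compare the ideals of consecutive minimal points. Theorem \ref{thupper}, which is the heart of the paper, is proved in Section \ref{sec4}. Section \ref{sec5} provides points with a prescribed exponent and completes the proofs of the other statements. Some questions are listed in Section \ref{sec6}.

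\section{Ideals with Small Hilbert Function} \label{sec2}

The material in this section is classical in substance (see \cite{IK} for \S\S\ref{subsec21} and \ref{subsec23}, and \cite{CH} for Lemma \ref{lemprod}). Apart from a theorem of Green, we prove the exact statements that will be used.

\subsection{Restriction to a General Line} \label{subsec21}

Let $S=\Q[T_0,T_1,T_2]$, and let $S_e$ be the space of forms of degree $e$. For a graded ideal $J$ we put
$$h_J(e)=\dim(S/J)_e\quad\mbox{and}\quad c_J(e)=\dim(S/(J,x))_e ,$$
where $x\in S_1$ is general. Thus $c_J(e)$ is the dimension of the cokernel of $x:(S/J)_{e-1}\to(S/J)_e$. It depends only on $J_e$, and $c_J(e)=0$ implies $c_J(e+1)=0$. We use two special cases of Green's hyperplane restriction theorem \cite{Green}: for $e\geq1$,
\begin{equation} \label{eqgreen}
h_J(e)\leq2e\ \Longrightarrow\ c_J(e)\leq1,\qquad\quad h_J(e)\leq e\ \Longrightarrow\ c_J(e)=0 .
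\end{equation}
Note that if a linear form $\ell$ divides all elements of $J_e$, then it divides all elements of $J$ of smaller degree.

\begin{Lem} \label{lemgcd}
Let $e\geq1$ be such that $c_J(e)=1$. Then $c_J(e+1)\leq1$. In case of equality, $J_{e+1}\subset(\ell)$ for some non-zero $\ell\in S_1$.
\end{Lem}

\begin{proof}
Let $R=S/(x)$, a ring of binary forms, and let $V\subset R_e$ be the image of $J_e$. It has dimension $e$. One has $\dim R_1V\geq\dim V+1$, with equality only if $V=gR_{\dim V-1}$ for some form $g$. (Dehomogenize, and argue by induction using the subspace $\{v\in V:tv\in V\}$.) Hence $c_J(e+1)\leq1$, and in case of equality the image of $J_{e+1}$ is $gR_e$ with $g$ linear. The zero set of $J_{e+1}$ then meets a general line, so it is infinite. Therefore the greatest common divisor of $J_{e+1}$ is not constant. Its restriction to the line $x=0$ divides $g$, so it is linear.
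\end{proof}

\begin{Lem} \label{lemci}
Let $s\geq1$. Assume that $x:(S/J)_{e-1}\to(S/J)_e$ is injective for $1\leq e\leq s$, that $c_J(s)\geq1$ and that $h_J(s)\leq2s$. Then one of the following holds:
\begin{itemize}
\item[(a)] $J_s\subset(\ell)$ for some non-zero $\ell\in S_1$;
\item[(b)] $h_J(s)=2s$, and the ideal $J'$ generated by $J_s$ satisfies $h_{J'}(e)=2s$ for all $e\geq s$.
\end{itemize}
\end{Lem}

\begin{proof}
We have $h_J(s)=c_J(0)+\cdots+c_J(s)$, and all terms are positive. If $s=1$ then $h_J(1)=2$, and (a) holds. Let $s\geq2$. If $c_J(e)=1$ for some $e$ with $1\leq e<s$, then Lemma \ref{lemgcd} gives $c_J(e)=\cdots=c_J(s)=1$, and (a) holds again.

Otherwise $(c_J(0),\ldots,c_J(s))=(1,2,\ldots,2,1)$. Then $h_J(s)=2s$, and $J$ contains a non-zero quadratic form $C$. Since $CS_{s-2}$ has codimension $2s+1$, we can write $J_s=CS_{s-2}\oplus\Q F$. If $C$ and $F$ are not coprime, their greatest common divisor is linear and we get (a). If they are coprime, then $J'$ agrees in degrees $e\geq s$ with the complete intersection $(C,F)$, whose Hilbert function in these degrees is $2s$.
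\end{proof}

\subsection{Finite Sets of Points} \label{subsec22}

By an {\em orbit} we mean an orbit $\Gamma$ of ${\rm Gal}(\Qbar/\Q)$ in $\PP^2(\Qbar)$. If $\Gamma$ has $n$ points and $J\subset S$ is its ideal, we denote by $\tau(\Gamma)$ the least $e$ such that $h_J(e)=n$. Recall that $n$ distinct points impose independent conditions on forms of any degree $e\geq n-1$.

\begin{Lem} \label{lemorbit}
Let $\Gamma$ be an orbit of $n$ points, not contained in a line. Let $J$ be its ideal and $\tau=\tau(\Gamma)$. Then $h_J(e)\geq\min(n,2e+1)$ for all $e\geq0$, and $n\geq2\tau$. If $n=2\tau$, then $J_e=S_{e-\tau}J_\tau$ for all $e\geq\tau$.
\end{Lem}

\begin{proof}
A general $x$ is not a zero divisor on $S/J$, so $c_J(e)\geq1$ exactly when $e\leq\tau$. Suppose that $h_J(s)\leq2s$ with $1\leq s\leq\tau$. Then $J_s\neq0$, and Lemma \ref{lemci} applies. A rational linear form $\ell\neq0$ vanishes at no point of $\Gamma$, because it would then vanish at all of them. So it cannot divide a non-zero element of $J$ of least degree, and case (a) is excluded. In case (b) we get $n\leq2s=h_J(s)$. Therefore $s=\tau$, $n=2\tau$, and $J'_e=J_e$ for $e\geq\tau$. All assertions follow.
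\end{proof}

\begin{Lem} \label{lemprod}
Let $\gamma_1,\ldots,\gamma_n\in\PP^2(\Qbar)$ be distinct, and let $e\geq n$. Over $\Qbar$, the forms of degree $e$ that vanish at these points are spanned by the products $\ell_1\cdots\ell_nM$, where $\ell_j$ is linear with $\ell_j(\gamma_j)=0$, and $M$ is a monomial.
\end{Lem}

\begin{proof}
This is clear for $n=1$. Let $n\geq2$, let $J$ be the ideal of $\gamma_1,\ldots,\gamma_{n-1}$ over $\Qbar$, and let $\ell,\ell'$ be independent linear forms vanishing at $\gamma_n$. The map $(A,B)\mapsto\ell A+\ell'B$, defined on $J_{e-1}\oplus J_{e-1}$, has kernel $\{(\ell'F,-\ell F):F\in J_{e-2}\}$. Its image thus has dimension
$$2(\dim S_{e-1}-n+1)-(\dim S_{e-2}-n+1)=\dim S_e-n .$$
So the image consists of all forms of degree $e$ vanishing at the $n$ points, and we conclude by induction.
\end{proof}

\subsection{Apolar Ideals} \label{subsec23}

Let $y:S_d\to\Q$ be a non-zero linear map, extended by linearity to complex forms. We say that a form $F$ of degree $e\leq d$ {\em kills} $y$ if $y(FS_{d-e})=0$. A set of forms kills $y$ if each of its elements does. The rational forms that kill $y$, together with all rational forms of degree greater than $d$, make up the apolar ideal $I=I(y)$. Put $A=S/I$, $h=h_I$, $c=c_I$, and
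$$e_0=\lfloor d/2\rfloor,\qquad e_1=\lceil d/2\rceil .$$

The pairing $(F,F')\mapsto y(FF')$ between $A_e$ and $A_{d-e}$ is perfect. Hence $h(e)=h(d-e)$, and $x:A_{e-1}\to A_e$ is injective if and only if $c(d+1-e)=0$. Let $\sigma=\sigma(y)$ be the largest $e$ with $c(e)\neq0$. Then this map is surjective for $e>\sigma$, and injective for $e\leq d-\sigma$. In particular, if $2\sigma\leq d$, then
\begin{equation} \label{eqk}
h(e)=k\ \mbox{ for }\ \sigma\leq e\leq d-\sigma,\quad\mbox{ where }\ k=k(y)=c(0)+\cdots+c(\sigma)\geq\sigma+1 .
\end{equation}

\begin{Lem} \label{lemsigma}
If $d\geq2$ and $h(e_0)\leq2e_0$, then $2\sigma\leq d$.
\end{Lem}

\begin{proof}
Suppose that $\sigma>e_0$. By \eqref{eqgreen} and Lemma \ref{lemgcd}, we have $c(e_0)=c(e_0+1)=1$ and $I_{e_0+1}\subset(\ell)$ for some $\ell$. Let $I'=\{F:\ell F\in I\}$. Since $I_{e_0}=\ell I'_{e_0-1}$,
$$h_{I'}(e_0-1)=h(e_0)-e_0-1\leq e_0-1 .$$
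As $c(e_0+1)\neq0$, there is a form $F\notin I$ of degree $e_1-1$ with $xF\in I_{e_1}\subset(\ell)$. Then $F=\ell F'$, with $F'\notin I'$ and $xF'\in I'_{e_1-1}$. In particular $I'\neq S$. So $e_0\geq2$, and $I'$ is the apolar ideal of the non-zero map $y'=y(\ell\,\cdot)$ on $S_{d-1}$. Now \eqref{eqgreen} gives $\sigma(y')\leq e_0-2$. Multiplication by $x$ into $(S/I')_{e_1-1}$ is therefore injective, which is a contradiction.
\end{proof}

A {\em cycle} is a finite Galois-stable multiset of points of $\PP^2(\Qbar)$, that is, a sum of orbits.

\begin{Lem} \label{lemcycle}
If $2\sigma+2\leq d$, there is a cycle $Z(y)=\{\alpha_1,\ldots,\alpha_k\}$ with the following properties.
\begin{itemize}
\item[(i)] For $\sigma\leq e<d-\sigma$, the determinant of multiplication by $u\in S_1$ from $A_e$ to $A_{e+1}$ is, as a polynomial in $u$, a non-zero multiple of $\prod_ju(\alpha_j)$.
\item[(ii)] If $\ell_1,\ldots,\ell_k$ are linear forms over $\Qbar$ with $\ell_j(\alpha_j)=0$, then $\ell_1\cdots\ell_k$ kills $y$.
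\item[(iii)] Every element of $I_1$ vanishes at all the $\alpha_j$.
\end{itemize}
\end{Lem}

\begin{proof}
For $u\in S_1$, define an endomorphism $B_u$ of $A_\sigma$ by $xB_u(a)=ua$. We have $x^2B_uB_{u'}(a)=uu'a$, and multiplication by $x^2$ is injective on $A_\sigma$. So the $B_u$ commute, and can be made simultaneously triangular over $\Qbar$. Since $B_x$ is the identity, the diagonal entries of $B_u$ are $u(\alpha_1),\ldots,u(\alpha_k)$ for some non-zero vectors $\alpha_j$. These define a cycle because $\det B_u$ is a polynomial with rational coefficients. Properties (i) and (iii) follow, by identifying $A_e$ with $A_\sigma$ through $x^{e-\sigma}$.

Let $F=u_1\cdots u_e$ be a product of linear forms, and put $a=B_{u_1}\cdots B_{u_e}(x^\sigma)$. By induction on $e$, we have $a=x^{\sigma-e}F$ in $A\otimes\Qbar$ if $e\leq\sigma$, and $x^{e-\sigma}a=F$ if $e\geq\sigma$. In (ii) the $j$-th diagonal entry of $B_{\ell_j}$ is zero, so $B_{\ell_1}\cdots B_{\ell_k}=0$. Since $k\geq\sigma$, this proves (ii).
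\end{proof}

\section{Heights and Minimal Points} \label{sec3}

In this section we fix $d\geq1$ and a point $\xi=(\xi_1,\xi_2)$ that satisfies the assumptions of Theorem \ref{thupper}, and we put $\Xi=(1,\xi_1,\xi_2)$. The use of minimal points, the determinant estimate, and the transfer of small annihilators from one minimal point to the previous one all come from Davenport and Schmidt \cite{DS}. The main new ingredient is Proposition \ref{propdich}.

\subsection{Heights of the Graded Pieces} \label{subsec31}

We give complex forms the norm $\|\cdot\|$ for which the monomials are orthonormal. For a point of $\PP^2(\Qbar)$ or a non-zero form over $\Qbar$, we let $H$ be the absolute multiplicative projective height, with Euclidean norms at the infinite places. For forms of degree at most $d$, Gelfond's lemma (\cite{BG}, \S1.6) gives
\begin{equation} \label{eqgelfond}
\|FF'\|\asymp\|F\|\,\|F'\|\quad\mbox{and}\quad H(FF')\asymp H(F)H(F') .
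\end{equation}
The height of a cycle $Z=\{\alpha_1,\ldots,\alpha_k\}$ is $H(Z)=\prod_jH(\alpha_j)$.

The height $H(V)\geq1$ of a subspace $V\subset S_e$ is the covolume of the lattice of integer forms in $V$, with $H(0)=1$. By Minkowski's second theorem, $V$ is spanned by integer forms of norm $\ll H(V)$. For $\ell\in S_1\setminus\{0\}$ and $e<d$, Gauss's lemma and \eqref{eqgelfond} give
\begin{equation} \label{eqline}
H(\ell V)\asymp H(\ell)^{\dim V}H(V) .
\end{equation}

An {\em approximant} is a linear map $y:S_d\to\Q$, with integer values on monomials, such that $X(y)=y(T_0^d)$ is positive. We put $L(y)=\max_M|y(M)-X(y)M(\Xi)|$, where $M$ runs through the monomials of degree $d$. Every complex form $F$ of degree $d$ then satisfies
\begin{equation} \label{eqbasic}
y(F)=X(y)F(\Xi)+O(\|F\|L(y)) .
\end{equation}

\begin{Lem} \label{lemheight}
Let $y:S_d\to\Q$ be linear and non-zero, with the notation of \S\ref{subsec23}.
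\begin{itemize}
\item[(a)] If $y$ is an approximant and $L(y)\leq1$, then $H(I_e)H(I_{d-e})\ll X(y)L(y)^{h(e)-1}$ for $0\leq e\leq d$.
\item[(b)] For $\sigma\leq e<d-\sigma$ we have $H(I_{e+1})\gg H(I_e)$. If moreover $2\sigma+2\leq d$, then $H(I_{e+1})\gg H(Z(y))H(I_e)$.
\end{itemize}
\end{Lem}

\begin{proof}
Identify $A_e\otimes\R$ with the orthogonal complement of $I_e$. The integer forms project onto a lattice $\Lambda_e$ in this space, of covolume $1/H(I_e)$.

(a) The pairing $y(FF')$ has a non-zero integer determinant in bases of $\Lambda_e$ and $\Lambda_{d-e}$. In orthonormal bases, its determinant is therefore at least $H(I_e)H(I_{d-e})$ in absolute value. By \eqref{eqbasic}, its matrix in these bases is the sum of a matrix of rank at most one with entries $O(X(y))$ and a matrix with entries $O(L(y))$. So this determinant is $O(X(y)L(y)^{h(e)-1})$.

(b) Let $D(u)$ be the determinant of $u:A_e\to A_{e+1}$ in bases of $\Lambda_e$ and $\Lambda_{e+1}$. This is a non-zero form in $u$, with integer coefficients. In orthonormal bases the same map has determinant $O(\|u\|^k)$. Hence $\|D\|\ll H(I_{e+1})/H(I_e)$. We have $\|D\|\geq H(D)\geq1$. If $2\sigma+2\leq d$, then $H(D)\asymp H(Z(y))$ by Lemma \ref{lemcycle} and \eqref{eqgelfond}.
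\end{proof}

\begin{Prop} \label{propdich}
Let $d\geq2$, let $y$ be an approximant and put $Q=X(y)^{1/d}$. Assume that $L(y)\leq1/Q$ and $h(e_0)\leq2e_0$. Then $2\sigma\leq d$ and, with $b=2\sigma+1-k$, one of the following holds:
\begin{itemize}
\item[(A)] $2\sigma+2\leq d$ and $H(Z(y))\ll Q$;
\item[(B)] $1\leq b\leq\sigma$ and $H(I_\sigma)\ll Q^b$.
\end{itemize}
\end{Prop}

\begin{proof}
Put $a=d-2\sigma$. By Lemma \ref{lemsigma} and \eqref{eqk} we have $a\geq0$, $k=h(e_0)\leq2e_0$ and $b\leq\sigma$. Lemma \ref{lemheight}(a) gives
$$H(I_\sigma)H(I_{d-\sigma})\ll Q^{d+1-k}=Q^{a+b} .$$
If $a\leq1$, then $\sigma=e_0$ and so $b\geq1$. Lemma \ref{lemheight}(b) yields $H(I_\sigma)^2\ll Q^{1+b}\leq Q^{2b}$, which is (B). If $a\geq2$, it yields
$$H(I_\sigma)^2H(Z(y))^a\ll Q^{a+b} .$$
For $b\leq0$ this implies (A). For $b\geq1$ it implies (B), unless $H(Z(y))\leq Q$.
\end{proof}

\subsection{Families of Forms} \label{subsec32}

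A {\em family} is a finite non-empty set $\cF$ of non-zero forms over $\Qbar$, of degree at most $d$, which is Galois-stable up to scalar factors. We put
$$H(\cF)=\max_{F\in\cF}H(F)\quad\mbox{and}\quad\delta(\cF)=\max_{F\in\cF}\frac{|F(\Xi)|}{\|F\|} .$$
The product of two families is the set of products of their elements, provided that the degrees remain at most $d$. By \eqref{eqgelfond}, $H$ and $\delta$ are multiplicative up to bounded factors.

Let $Z=\{\alpha_1,\ldots,\alpha_k\}$ be a cycle with $1\leq k\leq d$. We denote by $\cF_Z$ the family of all products $\ell_1\cdots\ell_k$ in which $\ell_j$ is one of the non-zero forms $\alpha_{j,r}T_s-\alpha_{j,s}T_r$. These span the linear forms that vanish at $\alpha_j$, and $H(\cF_Z)\ll H(Z)$.

A family is called {\em elementary} if it consists of one rational linear form, or if it equals $\cF_\Gamma$ for an orbit $\Gamma$ of at most $d-1$ points. Our assumptions on $\xi$ ensure that $\delta(\cE)>0$ for every elementary family $\cE$. By Northcott's theorem, there are only finitely many elementary families of bounded height, up to scalar factors.

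\begin{Lem} \label{lemliouville}
Let $\cF$ be a family and let $y$ be an approximant.
\begin{itemize}
\item[(a)] If $\cF$ kills $y$, then $X(y)\delta(\cF)\ll L(y)$.
\item[(b)] If it does not, then $H(\cF)\big(X(y)\delta(\cF)+L(y)\big)\gg1$.
\end{itemize}
\end{Lem}

\begin{proof}
For (a), apply \eqref{eqbasic} to $FT_0^{d-\deg F}$ with $F\in\cF$. For (b), choose $F\in\cF$ and a monomial $M$ with $y(FM)\neq0$, and let $K$ be a number field containing the coefficients of $F$. At a finite place of $K$, the absolute value of $y(FM)$ is at most the largest absolute value of these coefficients. For an embedding $\iota:K\to\C$, the form $F^\iota$ is proportional to an element of $\cF$. So \eqref{eqbasic} gives $|y(F^\iota M)|\ll\|F^\iota\|(X(y)\delta(\cF)+L(y))$. The product formula now proves (b).
\end{proof}

\subsection{Moving along the Sequence of Minimal Points} \label{subsec33}

Write $\cL=\cL_{v_d(\xi)}$. This function is positive, non-increasing, and tends to $0$. Let $X_1=1$, and let $X_2<X_3<\cdots$ be the integers at which it drops. For each $i$ we choose an approximant $y_i$, called a {\em minimal point}, such that $X(y_i)=X_i$ and $L(y_i)=\cL(X_i)$. We put $L_i=L(y_i)$ and $Q_i=X_i^{1/d}$.

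For the rest of this section we suppose that Theorem \ref{thupper} fails for $\xi$, that is, $X^{1/d}\cL(X)\to0$. Since $L_{i-1}=\cL(X_i-1)$, this gives
\begin{equation} \label{eqhyp}
\lim_{i\to\infty}Q_iL_{i-1}=0 .
\end{equation}

\begin{Lem} \label{lemback}
(a) If a family $\cF$ kills $y_i$ but not $y_{i-1}$, then $H(\cF)\gg1/L_{i-1}$. Thus $H(\cF)/Q_i$ tends to infinity with $i$, uniformly in $\cF$.

(b) For every $i_0$ there is a $j_0$ with the following property. If $j\geq j_0$ and a family $\cF$ with $\delta(\cF)>0$ kills $y_j$, then for some $i>i_0$ it kills $y_i$ but not $y_{i-1}$.
\end{Lem}

\begin{proof}
(a) Lemma \ref{lemliouville}(a) gives $X_{i-1}\delta(\cF)\leq X_i\delta(\cF)\ll L_i\leq L_{i-1}$. Now apply Lemma \ref{lemliouville}(b) to $y_{i-1}$.

(b) Choose $j_0>i_0$ such that all $y_i$ with $i\geq i_0$ lie in the span of $y_{i_0},\ldots,y_{j_0}$. If $\cF$ killed $y_{i_0},\ldots,y_j$, it would kill all these $y_i$. We would then have $\delta(\cF)\ll L_i/X_i$ for all $i\geq i_0$, hence $\delta(\cF)=0$.
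\end{proof}

The next lemma selects one factor of a product, as in Gelfond's transcendence criterion.

\begin{Lem} \label{lemfactor}
Suppose that for infinitely many $i$, the point $y_i$ is killed by a family $\cF_i$ which is a product of elementary families, with $H(\cF_i)\ll Q_i$. Then for infinitely many $j$, the point $y_j$ is killed by one of the elementary factors of some $\cF_i$.
\end{Lem}

\begin{proof}
By Lemma \ref{lemliouville}(a) we have $\delta(\cF_i)H(\cF_i)^{d+1}\ll Q_iL_i$, which tends to $0$. Since $\cF_i$ has at most $d$ factors, we can choose a factor $\cE_i$ such that $\delta(\cE_i)H(\cE_i)^{d+1}\to0$. The finiteness remark in \S\ref{subsec32} shows that $H(\cE_i)\to\infty$. Define $j$ by $X_j\leq H(\cE_i)^d<X_{j+1}$. Then $j\to\infty$, and
$$H(\cE_i)\big(X_j\delta(\cE_i)+L_j\big)\leq\delta(\cE_i)H(\cE_i)^{d+1}+Q_{j+1}L_j\longrightarrow0 .$$
By Lemma \ref{lemliouville}(b), $\cE_i$ kills $y_j$ when $i$ is large.
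\end{proof}

\section{The Upper Bound} \label{sec4}

We prove Theorem \ref{thupper} by contradiction, in six steps. The first three show that infinitely many minimal points are killed by an elementary family. To exclude this, we go back to an index $i$ at which such a family starts to kill the minimal points. There its height is much larger than $Q_i$, and we confront this with Proposition \ref{propdich}.

\begin{Step} \label{step1} Reduction to two variables.
\end{Step}

Let $\eta_1$ be a transcendental coordinate of $\xi$ if there is one. Otherwise let $\eta_1$ be an integer linear combination of the $\xi_j$ that generates $\Q(\xi)$. Let $\eta_2$ be a coordinate of $\xi$ outside $\Q+\Q\eta_1$. The point $(\eta_1,\eta_2)$ satisfies the assumptions of the theorem, and by \eqref{eqproj} it is a counterexample if $\xi$ is one. So we may adopt the setting of Section \ref{sec3}, including \eqref{eqhyp}.

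\begin{Step} \label{step2} We have $d\geq2$. Moreover, for infinitely many $i$, the space $I(y_i)_{e_1}$ does not kill $y_{i-1}$ and has codimension at most $d-1$.
\end{Step}

Let $r$ be the codimension of $I(y_i)_{e_1}\cap I(y_{i-1})_{e_1}$ in $S_{e_1}$. Consider the integer matrix $(y(MM'))$, with rows indexed by the monomials $M$ of degree $e_1$, and columns indexed by $y\in\{y_{i-1},y_i\}$ and the monomials $M'$ of degree $e_0$. It has rank $r$, and its entries are $M(\Xi)\cdot X(y)M'(\Xi)+O(L_{i-1})$. A non-zero minor of size $r$ gives $1\ll X_iL_{i-1}^{r-1}$. By \eqref{eqhyp}, it follows that $r\leq d$ for large $i$.

Suppose that $I(y_i)_{e_1}\subset I(y_{i-1})_{e_1}$ for all large $i$. These spaces are then eventually equal to a fixed space of codimension at most $d$, whose elements vanish at $\Xi$ by Lemma \ref{lemliouville}(a). So the prime ideal $J$ generated by the rational forms vanishing at $\Xi$ satisfies $h_J(e_1)\leq d\leq2e_1$. If $\xi$ is not algebraic, then $J$ is zero or is generated by one form of degree at least $2$, so $h_J(e_1)\geq2e_1+1$. If $\xi$ is algebraic, then its orbit has more than $d$ points. This orbit lies on no line, since such a line would be rational, so $h_J(e_1)>d$ by Lemma \ref{lemorbit}. Both cases are contradictory.

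Hence the inclusion fails for infinitely many $i$. When it fails and $i$ is large, the codimension of $I(y_i)_{e_1}$ is positive and less than $r$. This proves both assertions.

\begin{Step} \label{step3} Infinitely many $y_j$ are killed by an elementary family.
\end{Step}

Take a large index $i$ as in Step \ref{step2}, and put $y=y_i$. We have $h(e_0)=h(e_1)\leq d-1\leq2e_0$, so Proposition \ref{propdich} applies, with $k\leq d-1$. By Lemma \ref{lemfactor}, it suffices to find a product of elementary families, of height $\ll Q_i$, that kills $y$. In case (A) we take $\cF_{Z(y)}$, using Lemma \ref{lemcycle}(ii).

In case (B) we have $k\leq2\sigma$, so Lemma \ref{lemci} applies to $I$ with $s=\sigma$. Suppose that its conclusion (b) holds. Then $b=1$, and $I_\sigma$ is spanned by integer forms of norm $\ll Q_i$. These forms kill $y_{i-1}$ by Lemma \ref{lemback}(a). Since $h(e_1)=2\sigma$, we have $I_{e_1}=S_{e_1-\sigma}I_\sigma$. So $I_{e_1}$ kills $y_{i-1}$, contrary to the choice of $i$.

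Therefore $I_\sigma=\ell I'_{\sigma-1}$, where $\ell$ is a rational linear form and $I'=\{F:\ell F\in I\}$. As $\dim I_\sigma=\binom{\sigma+2}{2}-k\geq b$, Equation \eqref{eqline} gives
\begin{equation} \label{eqres}
H(\ell)^bH(I'_{\sigma-1})\ll Q_i^b .
\end{equation}
Put $k'=h_{I'}(\sigma-1)=k-\sigma-1=\sigma-b$. If $k'=0$, then $\ell S_{\sigma-1}\subset I$, so $\ell$ kills $y$. By \eqref{eqres}, the family $\{\ell\}$ is suitable.

Assume that $k'\geq1$. Then $I'$ is the apolar ideal of the non-zero map $y'=y(\ell\,\cdot)$ on $S_{d-1}$. Since $k'\leq\sigma-1$, Equation \eqref{eqgreen} shows that $\sigma'=\sigma(y')$ is at most $\sigma-2$. Hence $2\sigma'+2\leq d-1$, and the cycle $Z'=Z(y')$ is defined. We have $\sigma'\leq\sigma-1\leq d-1-\sigma'$, so by \eqref{eqk} this cycle has $k'$ points and $k'\geq\sigma'+1$. Lemma \ref{lemheight}(b), applied to $y'$ in degree $d-1$, yields
$$H(I'_{\sigma-1})\gg H(Z')^{\sigma-1-\sigma'}\geq H(Z')^{\sigma-k'}=H(Z')^b .$$
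With \eqref{eqres} we obtain $H(\ell)H(Z')\ll Q_i$. The product of $\{\ell\}$ and $\cF_{Z'}$ kills $y$, so it is suitable.

\begin{Step} \label{step4} For large $j$, the point $y_j$ is killed by no elementary family $\cF_\Gamma$ where $\Gamma$ is a single point or is not contained in a line.
\end{Step}

Suppose otherwise. By Lemma \ref{lemback} there are arbitrarily large $i$, and such orbits $\Gamma$ depending on $i$, for which $\cF_\Gamma$ kills $y=y_i$ but not $y_{i-1}$, and $H(\Gamma)/Q_i\to\infty$. Let $n$ be the number of points of $\Gamma$, let $J$ be its ideal and $\tau=\tau(\Gamma)$. We have $2\tau\leq n\leq d-1$. This follows from Lemma \ref{lemorbit}, except when $n=1$, in which case $\tau=0$.

By Lemma \ref{lemprod}, $y$ vanishes on $J_d$. Choosing conjugate coordinate vectors for the points of $\Gamma$, we can thus write $y(F)=\sum_{\gamma\in\Gamma}\mu_\gamma F(\gamma)$ in a unique way. The $\mu_\gamma$ are conjugate to one another, so none of them is zero. As $\Gamma$ imposes independent conditions in all degrees at least $\tau$, we deduce that
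$$I_e=J_e\quad\mbox{for }e\leq d-\tau .$$
Since $d-\tau\geq\tau+1$, it follows that $\sigma=\tau$ and $h(e_0)=k=n\leq2e_0$. So Proposition \ref{propdich} applies.

In case (A), evaluation at the points of $\Gamma$ makes multiplication by $u$ diagonal, so $Z(y)=\Gamma$ by Lemma \ref{lemcycle}(i). Then $H(\Gamma)\ll Q_i$, which is false for large $i$. In case (B) we have $n\leq2\tau$, hence $n=2\tau$ and $b=1$. Then $J_\tau$ is spanned by integer forms of norm $\ll Q_i$, and it kills $y_{i-1}$ by Lemma \ref{lemback}(a). By Lemma \ref{lemorbit}, $J_n$ also kills $y_{i-1}$. So does $\cF_\Gamma\subset J_n\otimes\Qbar$, which is again a contradiction.

\begin{Step} \label{step5} For large $j$, the point $y_j$ is killed by no non-zero rational linear form.
\end{Step}

Suppose otherwise. By Lemma \ref{lemback} there are arbitrarily large $i$, and rational linear forms $\ell$ killing $y=y_i$, with $H(\ell)/Q_i\to\infty$. We have $h(e_0)\leq e_0+1\leq2e_0$, so Proposition \ref{propdich} applies. As $c(e)\leq1$ for all $e$, we have $k=\sigma+1$ and $b=\sigma$.

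In case (B), the space $I_\sigma=\ell S_{\sigma-1}$ has dimension at least $\sigma$, so \eqref{eqline} gives $H(\ell)\ll Q_i$. Hence we are in case (A) for large $i$. The points of $Z(y)$ lie on the line $\ell=0$, by Lemma \ref{lemcycle}(iii). If two of them, $\alpha$ and $\alpha'$, were distinct, we would have $H(\ell)\ll H(\alpha)H(\alpha')\leq H(Z(y))\ll Q_i$. So for large $i$ the cycle $Z(y)$ is a multiple of one rational point. Lemma \ref{lemfactor}, applied to the families $\cF_{Z(y_i)}$, now contradicts Step \ref{step4}.

\begin{Step} \label{step6} Conclusion.
\end{Step}

By Steps \ref{step3}, \ref{step4} and \ref{step5}, infinitely many $y_j$ are killed by an elementary family $\cF_\Gamma$ where $\Gamma$ has at least two points and lies on a line. This line is rational, with equation $\ell=0$ say. By Lemma \ref{lemprod}, $y_j$ vanishes on $\ell S_{d-1}$. This contradicts Step \ref{step5}, and Theorem \ref{thupper} is proved. \qed

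\section{Points with Prescribed Exponent} \label{sec5}

We now adapt Khintchine's construction of singular vectors \cite{Khintchine}. Versions of it on manifolds and varieties appear in \cite{KMW}, \cite{PRquad} and \cite{Poels}. The idea of prescribing an upper limit exactly by a connectedness argument is due to Agin and Weiss \cite{AW}. Here rational curves of degree at most $d$ play the role of their lines.

\subsection{The Construction} \label{subsec51}

Let $G\subset{\rm GL}_{N+1}$ be a connected algebraic group over $\Q$, let $v=(1,0,\ldots,0)$, and let $\cZ$ be the Zariski closure of the orbit of $v$ in $\PP^N$. Let $u_1,\ldots,u_n$ be homomorphisms, defined over $\Q$, from the additive group to $G$. We assume that:
\begin{itemize}
\item[(i)] the map $\Psi(t)=u_1(t_1)\cdots u_n(t_n)$ has Zariski dense image in $G$;
\item[(ii)] the orbit $Gv$ spans $\C^{N+1}$;
\item[(iii)] the coordinates of each $u_j(t)v$ are polynomials of degree at most $d$.
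\end{itemize}
A point of $\cZ(\R)$ is called {\em generic} if it lies on no proper subvariety of $\cZ$ defined over $\Q$. By (ii), generic points are totally irrational.

Let $\Omega$ be the open set of those $g\in G(\R)$ for which $gv$ has a non-zero first coordinate, and write $(1:\theta(g))$ for the corresponding point of $\cZ$. We use the following theorem of Kleinbock and Margulis \cite{KMa}. If $\theta(t)$ is an analytic map from a ball to $\R^N$, whose image lies in no affine hyperplane, then $\theta(t)$ is not very well approximable for almost all $t$. This means that
\begin{equation} \label{eqkm}
\cL_{\theta(t)}(X)=X^{-1/N+o(1)}\quad\mbox{for almost all }t .
\end{equation}
By (i) and (ii), this applies to $t\mapsto\theta(g\Psi(t))$ near $t=0$, for every $g\in\Omega$.

\begin{Prop} \label{propconstr}
Let $\varphi$ be a positive function on the positive integers. Assume that $X^{1/d}\varphi(X)\to\infty$, and that $\varphi(X)\leq X^{-\mu}$ for some $\mu>1/N$ and all large $X$. Then uncountably many generic points $(1:\theta)\in\cZ(\R)$ satisfy $\cL_\theta(X)<\varphi(X)$ for all integers $X\geq1$, and $\limsup\cL_\theta(X)/\varphi(X)=1$.
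\end{Prop}

\begin{proof}
For integers $X,Y\geq1$ and $g\in\Omega$, put
$$r_X(g)=\cL_{\theta(g)}(X)/\varphi(X)\quad\mbox{and}\quad f_Y(g)=\sup_{X\geq Y}r_X(g) .$$
Each $r_X$ is continuous. A {\em segment} is a path $t\mapsto gu_j(t)$ in $\Omega$, defined on a compact interval, with $g\in G(\Q)$. By (iii), along a segment the point $\theta$ stays in a rational affine subspace of dimension at most $d$. On this subspace, all coordinates are rational affine functions of at most $d$ of them. So Dirichlet's theorem gives $\cL_\theta(X)\leq CX^{-1/d}$, with $C$ depending only on the subspace. Hence $r_X\to0$ uniformly on the segment, and {\em $f_Y$ is continuous along every segment}.

Let $g\in G(\Q)\cap\Omega$ satisfy $f_1(g)<1$. Let $U\subset\Omega$ be an open neighbourhood of $g$, let $P$ be a non-zero regular function on $G$ defined over $\R$, and let $s\geq1$. We claim that there is a $g'\in G(\Q)\cap U$ such that
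\begin{equation} \label{eqclaim}
f_1(g')<1,\qquad P(g')\neq0,\qquad r_X(g')>1-1/s\ \mbox{ for some }X\geq s .
\end{equation}

By (i), the polynomial $P(g\Psi(t))$ is not zero. Choose small rationals $t_1,\ldots,t_n$ one after the other, in such a way that it remains non-zero after each substitution. By continuity along segments, we can keep each point $gu_1(t_1)\cdots u_j(t_j)$ in $U$, with $f_1<1$. After replacing $g$ with $g\Psi(t)$ and shrinking $U$, we may thus assume that $P$ does not vanish on $U$.

Since $\theta(g)$ is rational, there is a $Y\geq s$ with $f_Y(g)=0$. Shrink $U$ again, so that $r_X<1$ on $U$ for all $X<Y$. Let $K$ be a small open cube centred at $0$, with $g\Psi(K)\subset U$. The set of $t\in K$ such that $f_Y(g\Psi(t))>1$ is open, and it is non-empty by \eqref{eqkm}. Pick a rational point $t$ in it. Moving the coordinates from $0$ to $t_1,\ldots,t_n$ in this order joins $g$ to $g\Psi(t)$ by $n$ segments inside $U$. Along this path, $f_Y$ varies continuously from $0$ to a value greater than $1$. So the path contains a rational point $g'$ with $1-1/s<f_Y(g')<1$. This proves \eqref{eqclaim}.

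Let $(P_s)_{s\geq1}$ be a sequence of non-zero regular functions on $G$. Start from the identity, where $f_1=0$, and apply the claim repeatedly. We obtain rational points $g_s$ with $f_1(g_s)<1$, and nested compact neighbourhoods $B_s\subset\Omega$ of them, such that the following holds on $B_s$: the function $P_s$ does not vanish, $r_X<1$ for all $X\leq s$, and $r_X>1-1/s$ for some $X\geq s$. Any $g\in\bigcap B_s$ satisfies $r_X(g)<1$ for all $X$, and $\limsup r_X(g)=1$.

To make $(1:\theta(g))$ generic, we include among the $P_s$ all non-zero functions $g\mapsto F(gv)$, where $F$ is a rational form. By (ii), we can also make this point avoid any given countable union of real hyperplanes. So the points obtained form an uncountable set.
\end{proof}

\begin{Cor} \label{corvalues}
If $N>d$, every $\lambda\in[1/N,1/d]$ is the uniform exponent of uncountably many generic points of $\cZ(\R)$.
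\end{Cor}

\begin{proof}
For $\lambda=1/N$ use \eqref{eqkm}. Otherwise take $\varphi(X)=X^{-\lambda}\log(X+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thspec} and Corollary \ref{corinh}} \label{subsec52}

Suppose that no non-zero rational polynomial of degree at most $d$ vanishes at $\xi\in\R^m$, with $m\geq2$. Then $1,\xi_1,\xi_2$ are linearly independent, and $[\Q(\xi):\Q]\geq N+1>d$. So $1/N\leq\lh_d(\xi)\leq1/d$ by Dirichlet's theorem and Theorem \ref{thupper}.

Conversely, let the group of translations of affine $m$-space act on the dual of the space of polynomials of degree at most $d$. Let $v$ be evaluation at $0$, and let $u_j$ translate the $j$-th coordinate. Then (i)--(iii) hold, and $N>d$. The generic points are the points $(1:v_d(\xi))$ with $\xi_1,\ldots,\xi_m$ algebraically independent. So Corollary \ref{corvalues} provides all values in $[1/N,1/d]$. For the last assertion of Theorem \ref{thspec}, we may assume that $\psi$ is positive, and we apply Proposition \ref{propconstr} with $\varphi(X)=X^{-1/d}\min(\psi(X),\log(X+1))$.

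\medskip

For $\theta\in\R^N$ and $\beta\in\R$, let $w(\theta,\beta)$ be the supremum of those $w$ such that, for arbitrarily large $B$, some integers $a_j$ with $|a_j|\leq B$ satisfy ${\rm dist}(\sum a_j\theta_j-\beta,\Z)\leq B^{-w}$. Bugeaud and Laurent \cite{BL} proved that $w(\theta,\beta)\geq1/\lh(\theta)$ for all $\beta$, with equality for almost all $\beta$. We apply this to $\theta=v_d(\xi)$. The constant term of the resulting polynomial is $O(B)$, which does not affect the exponent. Corollary \ref{corinh} then follows from Theorems \ref{thupper} and \ref{thspec}. \qed

\subsection{Proof of Theorem \ref{thflag}} \label{subsec53}

Let $V$ be the given representation and $\chi$ its highest weight. Choose $j$ with $d_j=d$, such that $\omega_j$ belongs to a simple factor of rank at least $2$. Let $W$ and $V'$ be the irreducible representations of highest weights $\omega_j$ and $\chi-d\omega_j$, with rational highest weight vectors $w$ and $v'$. Then $V$ is the subrepresentation of ${\rm Sym}^dW\otimes V'$ generated by $w^d\otimes v'$. The orbit $\cZ_j$ of $w$ in $\PP(W)$ has dimension at least $2$. So the forms of degree $d$ restricted to $\cZ_j$ span a space of dimension at least $\binom{d+2}{2}>d+1$.

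Let $s\neq0$ be a rational linear form on $V'$, and let $F$ be a rational form of degree $d$ on $W$. Then $F\otimes s$ defines a rational linear form on $V$. If it is zero, then $F(gw)s(gv')=0$ for all $g\in G$. Since $G$ is irreducible as a variety and $s(gv')$ is not identically zero, $F$ then vanishes on $\cZ_j$. In particular $N>d$.

Consider a totally irrational point of $\cZ(\R)$. It is represented by a vector $\eta^d\otimes\zeta$, with $\eta$ and $\zeta$ real. After choosing $s$ and rational coordinates on $W$, and rescaling, we may assume that $s(\zeta)=1$ and $\eta=(1,\xi)$. The value of $F\otimes s$ at this vector is $F(1,\xi)$. By total irrationality, it can be zero only if $F$ vanishes on $\cZ_j$. So the monomials of degree at most $d$ in $\xi$ span a $\Q$-vector space of dimension greater than $d+1$. This forces both assumptions of Theorem \ref{thupper}. Moreover $(1,v_d(\xi))$ is the image of $\eta^d\otimes\zeta$ under a rational linear map. By \eqref{eqproj}, the uniform exponent of our point is at most $\lh_d(\xi)\leq1/d$.

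For the converse, we apply \S\ref{subsec51} to the image of $G$ in ${\rm GL}(V)$, with $v$ a highest weight vector. The root subgroups attached to the simple roots and to their opposites generate $G$. So a finite product of them, with repetitions, is Zariski dense, which gives (i). Condition (ii) holds because $V$ is irreducible. The subgroup attached to a simple root fixes $v$, and the one attached to the opposite of the $i$-th simple root moves $v$ along a polynomial curve of degree $d_i\leq d$. This gives (iii), and Corollary \ref{corvalues} completes the proof. \qed

\section{Open Questions} \label{sec6}

Theorem \ref{thflag} leaves out the case where the largest coefficient $d_j$ occurs only on factors of rank one. Besides the rational normal curves of degree $d\geq3$, the first example is $\PP^1\times\PP^1$ embedded by forms of bidegree $(d',d)$, with $1\leq d'\leq d$ and $d\geq2$. Corollary \ref{corvalues} shows that its spectrum contains $[1/N,1/d]$. Does it contain anything else?

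\smallskip

Theorems \ref{thupper} and \ref{thspec} determine the fastest possible decay of $\cL_{v_d(\xi)}$ up to a factor that tends to infinity arbitrarily slowly. For $d\geq2$, can $X^{1/d}\cL_{v_d(\xi)}(X)$ be bounded when $\xi_1$ and $\xi_2$ are algebraically independent?

\smallskip

For groups that are not split the answer must take another form, since \cite{PRquad} gives irrational values of $\lh(\cZ)$ for spheres. It would be interesting to find the spectrum of a sphere of dimension at least $2$, embedded by forms of degree $d\geq2$.

\begin{thebibliography}{99}

\bibitem{AW} A. Agin and B. Weiss, {\em The Dirichlet spectrum}, arXiv:2412.05858.

\bibitem{Badziahin} D. Badziahin, {\em Upper bounds for the uniform simultaneous Diophantine exponents}, arXiv:2107.11134.

\bibitem{BG} E. Bombieri and W. Gubler, {\em Heights in Diophantine Geometry}, Cambridge University Press, 2006.

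\bibitem{BL} Y. Bugeaud and M. Laurent, {\em On exponents of homogeneous and inhomogeneous Diophantine approximation}, Moscow Math. J. {\bf 5} (2005), 747--766.

\bibitem{CH} A. Conca and J. Herzog, {\em Castelnuovo--Mumford regularity of products of ideals}, Collect. Math. {\bf 54} (2003), 137--152.

\bibitem{DS} H. Davenport and W. M. Schmidt, {\em Approximation to real numbers by algebraic integers}, Acta Arith. {\bf 15} (1969), 393--416.

\bibitem{Green} M. Green, {\em Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, in Algebraic Curves and Projective Geometry, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

\bibitem{IK} A. Iarrobino and V. Kanev, {\em Power Sums, Gorenstein Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{Khintchine} A. Khintchine, {\em \"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo {\bf 50} (1926), 170--195.

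\bibitem{KMa} D. Kleinbock and G. Margulis, {\em Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. {\bf 148} (1998), 339--360.

\bibitem{KMo} D. Kleinbock and N. Moshchevitin, {\em Simultaneous Diophantine approximation: sums of squares and homogeneous polynomials}, Acta Arith. {\bf 190} (2019); arXiv:1803.09306.

\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, {\em Singular vectors on manifolds and fractals}, Israel J. Math. {\bf 245} (2021), 589--613.

\bibitem{Laurent} M. Laurent, {\em Simultaneous rational approximation to the successive powers of a real number}, Indag. Math. {\bf 14} (2003), 45--53.

\bibitem{Poels} A. Po\"els, {\em A class of maximally singular sets for rational approximation}, arXiv:1909.12159.

\bibitem{PRquad} A. Po\"els and D. Roy, {\em Rational approximation to real points on quadratic hypersurfaces}, J. London Math. Soc. {\bf 103} (2021); arXiv:1909.01499.

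\bibitem{PRpowers} A. Po\"els and D. Roy, {\em Simultaneous rational approximation to successive powers of a real number}, Trans. Amer. Math. Soc. {\bf 375} (2022), 6385--6415.

\bibitem{RoyPLMS} D. Roy, {\em Approximation to real numbers by cubic algebraic integers I}, Proc. London Math. Soc. {\bf 88} (2004), 42--62.

\bibitem{RoyConics} D. Roy, {\em Rational approximation to real points on conics}, Ann. Inst. Fourier {\bf 63} (2013); arXiv:1205.4600.

\bibitem{Schleischitz} J. Schleischitz, {\em An equivalence principle between polynomial and simultaneous Diophantine approximation}, arXiv:1704.00055.

\end{thebibliography}

\end{document}
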